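\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Acal{\mathcal A}
\newcommand\Dcal{\mathcal D}
\newcommand\Pcal{\mathcal P}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A hyperbolic Gage--Hamilton theorem]
{A Gage--Hamilton theorem for the hyperbolic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue the hyperbolic mean curvature flow of closed convex plane curves through shock waves, up to extinction. The data may be arbitrarily large and need not be smooth. They include every strictly convex curve released from rest or with constant inward speed. First, we prove a comparison principle, and hence uniqueness, for weak solutions with concave arrival time. The proof identifies the characteristics with the minimizers of an obstacle problem. Second, we construct a global solution, which depends continuously on the data and extends the classical one. Third, we show that the strictly convex curves above remain strictly convex and shrink to a point. Fourth, we show that this point is never round unless the curve is a circle, since a corner of definite size forms and persists. Regular polygons, on the other hand, are stable within their symmetry class. The same theorems hold for converging fronts in Whitham's geometrical shock dynamics.
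\end{abstract}

\maketitle

\section{Introduction}

This paper describes the entire life of a closed convex plane curve under the hyperbolic mean curvature flow of LeFloch and Smoczyk \cite{LS}. For curves, the normal form of this flow is
\begin{equation}\tag{HMCF}
F_t=\sigma\nu,\qquad \sigma_t=e\,\kappa,\qquad e=e(\sigma):=\tfrac12(1+\sigma^2),
\end{equation}
where $\nu$ is the inward unit normal, $\kappa$ the curvature, and $e$ the energy density.

Under the parabolic flow, every convex curve shrinks smoothly to a round point \cite{GH}. For (HMCF), it is shown in \cite{LS} that the classical solution breaks down in finite time, but not what becomes of the curve. Shock waves, which here are corners, may appear while the curve still encloses positive area. The weak solutions constructed in \cite{LS} are graphs with data of small total variation. They cannot describe a closed curve, whose normal turns by $2\pi$ and whose speed must become infinite if it collapses to a point. A hyperbolic version of the Gage--Hamilton theorem therefore needs a theory of weak solutions in the large. We provide one for convex curves and obtain, in particular, the following statement.

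\smallskip
{\sl Let a closed strictly convex curve start from rest, or with constant inward speed. Then there is a unique global weak solution with concave arrival time. The curve stays strictly convex and shrinks to a point in finite time. Unless it is a circle, it has, at all times close to extinction, a corner whose angle is bounded away from zero.}
\smallskip

The results are arranged as follows. In Section~\ref{S-struct} we define weak solutions by means of the local conservation of energy, which is invariant under rotations. We also introduce the class of compressive data, which in the smooth case is given by $|\del_s\sigma|\le\sqrt e\,\kappa$. In Section~\ref{S-comp} we prove a comparison principle for weak solutions (Theorem~\ref{T-comp}). This is the main new tool, since coupled systems of conservation laws do not usually preserve any order. In Section~\ref{S-poly} we solve the flow exactly for polygons, and in Section~\ref{S-global} we deduce global well-posedness (Theorem~\ref{T-global}). Section~\ref{S-point} establishes convergence to a point (Theorem~\ref{T-point}). In Section~\ref{S-shape} we prove the persistence of corners and the stability of regular polygons (Theorems~\ref{T-corner} and~\ref{T-stable}). Section~\ref{S-GSD} transfers these results to geometrical shock dynamics. Non-compressive data and higher dimensions are not treated.

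Smooth convex solutions of the related flow $\sigma_t=\kappa$ were studied by Kong, Liu and Wang \cite{KLW}, by means of a maximum principle for hyperbolic equations with smooth coefficients. The preprint version of their paper anticipates a round limit, whereas corners were observed numerically in \cite{DN}. Our jump relations are those of Whitham's theory of shock fronts \cite{W}, also known as kinematical conservation laws; see \cite{BP} for the Riemann problem. In that theory, Schwendeman and Whitham \cite{SW} found the regular polygonal solutions and observed numerically that perturbed circles become polygonal. The formation of corners before focusing was predicted in \cite{MPSW}. We know of no earlier well-posedness or extinction theorem for general convex fronts with shocks in either model.

The construction uses front tracking in the sense of Dafermos \cite{D}. Its ancestors among large-data results are the theorems of Nishida \cite{N} and of Smoller and Johnson \cite{SJ}. Uniqueness for a system under a one-sided condition goes back to Oleinik \cite{O}, who used duality. Our proof instead combines calibrated curves, as in Hamilton--Jacobi theory \cite{CS}, with an analogue of the classical fact that a path outside a convex body can be shortened by moving it onto the body \cite{BF}. Standard facts on concave functions are taken from \cite{R}.

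\section{Structure equations and weak solutions}\label{S-struct}

We identify $\R^2$ with $\mathbb C$ and orient curves counterclockwise. We write $\nu=\exp(i\theta)$, so that $\xi:=-i\nu$ is the unit tangent. By \cite[Section 4]{LS}, the energy $dm:=e\,ds$ is conserved along normal trajectories. With $m$ as parameter, the flow satisfies
\begin{equation}\label{F}
F_t=\sigma\nu,\qquad F_m=\frac{\xi}{e(\sigma)}.
\end{equation}
The map $F$ is periodic in $m$, and the period is the total energy $E$. Set
$$
c(\sigma):=e^{3/2},\qquad \omega(\sigma):=\sqrt2\,\arsinh\sigma .
$$
For smooth solutions, the equations $\sigma_t=e\kappa$ and $\theta_t=\sigma_s$ become
\begin{equation}\label{diag}
\omega_t=c\,\theta_m,\qquad \theta_t=c\,\omega_m .
\end{equation}
Hence $\omega\mp\theta$ is constant along the {\sl $\pm$ characteristics} $\dot m=\pm c$. We consider only speeds $\sigma\ge0$, so that $c\ge c_0:=c(0)>0$ and $e\ge e_0:=e(0)>0$.

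\subsection*{Jump relations}

For distinct speeds $a,b$, define $c(a,b)>0$ and $\alpha(a,b)\in(0,\pi/2)$ by
\begin{equation}\label{calpha}
c(a,b)^2=\frac{b^2-a^2}{e(a)^{-2}-e(b)^{-2}},\qquad
\tan^2\frac{\alpha(a,b)}2=\frac{b-a}{b+a}\,\frac{e(b)-e(a)}{e(b)+e(a)},
\end{equation}
and set $\alpha(a,a)=0$. The following relation expresses the continuity of $F$ across a line $\dot m=\lambda$.

\begin{lemma}\label{L-jump}
Two distinct states $(\sigma_l,\nu_l)$, $(\sigma_r,\nu_r)$ with positive speeds satisfy
\begin{equation}\label{RH}
\sigma_l\nu_l+\lambda\frac{\xi_l}{e_l}=\sigma_r\nu_r+\lambda\frac{\xi_r}{e_r}
\end{equation}
if and only if $\sigma_l\ne\sigma_r$ and, after interchanging the states if necessary,
\begin{equation}\label{shock}
\theta_r-\theta_l=\alpha(\sigma_l,\sigma_r)\pmod{2\pi},\qquad
\lambda=\sgn(\sigma_l-\sigma_r)\,c(\sigma_l,\sigma_r).
\end{equation}
\end{lemma}

\begin{proof}
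Both sides of \eqref{RH} have the form $\nu(\sigma-i\lambda/e)$, so equal speeds force equal states. For distinct speeds, equality of the moduli means $|\lambda|=c(\sigma_l,\sigma_r)$. Equality of the arguments means
$$
\theta_r-\theta_l=\arctan\frac{\lambda}{\sigma_re_r}-\arctan\frac{\lambda}{\sigma_le_l}.
$$
This angle has the sign of $\lambda(\sigma_l-\sigma_r)$, and its cosine is
$(\sigma_le_r+\sigma_re_l)/(\sigma_le_l+\sigma_re_r)=\cos\alpha(\sigma_l,\sigma_r)$.
\end{proof}

\begin{remark}
A corner cannot be required to respect all conservation laws of the smooth flow. For graphs, \cite{LS} retains the vertical component of the momentum law $(\sigma\nu/e)_t=((1-e)\xi)_m$. A closed curve has no vertical direction. However, the scalar product of the momentum flux $\lambda\sigma\nu/e+(1-e)\xi$ with the velocity \eqref{RH} of the corner equals $\lambda$ on both sides. Thus our corners satisfy the jump condition of \cite{LS} in the frame in which they move vertically.
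\end{remark}

We now collect the properties of the function $e$ on which the proofs depend.

\begin{lemma}\label{L-struct}
Let $a<b$ and $d:=\omega(b)-\omega(a)$.
\begin{enumerate}[1.]
\item The Lax inequalities $c(a)<c(a,b)<c(b)$ hold.

\item One has $\alpha(a,b)<d$. The angle $\alpha(a,b)$ increases strictly when $[a,b]$ is enlarged, and tends to $\pi/2$ as $b\to\infty$. Moreover, $\alpha$ is a distance, and $\alpha(a,b)<\alpha(a,z)+\alpha(z,b)$ for $z\notin\{a,b\}$.

\item For fixed $d$, the angle $\alpha(a,b)$ is nonincreasing in $a$. Its limit $\alpha_\infty(d)$ as $a\to\infty$ is increasing and strictly concave in $d$, with $\alpha_\infty(0)=0$, $\alpha_\infty'(0)=1$ and $\alpha_\infty(\infty)=\pi/2$.

\item The function
$$
L(V):=\max_{0\le\sigma\le V}e(\sigma)\sqrt{V^2-\sigma^2}
$$
is increasing and convex. The maximum is attained at a given $\sigma>0$ exactly when $V^2=\sigma^2+(c/e)^2$. In that case $L(V)=c(\sigma)$, and $qL(V/q)<L(V)$ for all $q>1$.
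\end{enumerate}
\end{lemma}

\begin{proof}
1. The derivative of $e^{-2}$ with respect to $\sigma^2$ is $-1/c^2$, and $c$ is strictly increasing. The claim follows from the mean value theorem.

2. We have $\tan(\alpha/2)=(b-a)/\sqrt{2+a^2+b^2}$, which decreases in $a$ and tends to $1$ as $b\to\infty$. We compute
$$
\del_b\alpha=\frac{2+a^2+ab}{(1+a^2-ab+b^2)\sqrt{2+a^2+b^2}}>0,
$$
which equals $\omega'(b)$ when $a=b$. For $a<b$,
$$
\aligned
\del_a\log\del_b\alpha
&\ge\frac{a+b}{2+a^2+ab}-\frac{2a-b}{1+a^2-ab+b^2}\\
&=\frac{(b-a)\big(3+(a+b)^2\big)}{(2+a^2+ab)(1+a^2-ab+b^2)}>0.
\endaligned
$$
Hence $\del_b\alpha(a,b)<\del_b\alpha(z,b)\le\omega'(b)$ for $a<z\le b$. Integration in $b$ gives $\alpha<d$, as well as the strict triangle inequality for $a<z<b$. For $z\notin[a,b]$ the latter follows from monotonicity.

3. Write $a=\sinh(u-\delta)$ and $b=\sinh(u+\delta)$ with $\delta=d/(2\sqrt2)$. Then
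$$
\tan^2\frac\alpha2=2\sinh^2\delta\ \frac{1+\cosh2u}{1+\cosh2u\cosh2\delta},
$$
which decreases to $\tanh\delta\tanh2\delta$ as $u$ increases. The geometric mean of two nonnegative concave functions is concave, and $\arctan$ is increasing and strictly concave on $[0,\infty)$. The properties of $\alpha_\infty$ follow.

4. With $z=\sigma^2$, the derivative of $(1+z)^2(V^2-z)$ is $(1+z)(2V^2-1-3z)$. This locates the maximum. It gives $L=V/2$ for $V^2\le1/2$, and $L=((1+V^2)/3)^{3/2}$ otherwise. This function is $C^1$ and convex, and $L(V)/V$ is strictly increasing for $V^2\ge1/2$.
\end{proof}

\subsection*{Arrival times}

Initial data consist of a bounded open convex set $\Omega$ and a speed $\sigma_0\ge0$. The speed is defined at the {\sl regular points} of $\del\Omega$, that is, where the normal is unique. Let $\angle(x,y)\in[0,\pi]$ denote the angle between the normals at two regular points.

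\begin{definition}
The data are {\sl compressive} if $\alpha(\sigma_0(x),\sigma_0(y))\le\angle(x,y)$ for all regular $x,y$. They are {\sl strictly compressive} if
\begin{equation}\label{strict}
|\omega(\sigma_0(x))-\omega(\sigma_0(y))|<\angle(x,y)\qquad\text{for all regular }x\ne y .
\end{equation}
\end{definition}

By Lemma~\ref{L-struct}, compressive speeds are bounded, and strictly compressive data are compressive. A constant speed is always compressive, and it is strictly compressive exactly when $\Omega$ is strictly convex. Smooth data are compressive if and only if $|\del_s\sigma_0|\le(c/e)\kappa$, and the strict inequality implies \eqref{strict}.

We describe an inward motion by the time $\tau(x)$ at which the curve passes through $x$, so that $\nabla\tau=\nu/\sigma$. Accordingly, with any vector $p\ne0$ we associate the state $\sigma=1/|p|$, $\nu=p/|p|$.

\begin{definition}
Let $\tau$ be continuous and concave on $\overline\Omega$, with $\tau=0$ on $\del\Omega$ and $T:=\max\tau>0$. Set $K_t:=\{\tau\ge t\}$ and $S:=K_T$. We call $\tau$ a {\sl weak solution} if the state associated with $\nabla\tau$ satisfies
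\begin{equation}\label{weak}
\int_\Omega e(\sigma)\,\nu\cdot\nabla\phi\,dx+\int_{\del\Omega}e(\sigma_0)\,\phi\,ds=0,
\qquad \phi\in C_c^\infty(\R^2\setminus S).
\end{equation}
The solution is {\sl global} if $S$ has empty interior.
\end{definition}

The moving curve is $\del K_t$ for $0\le t<T$. By concavity, the state associated with any element of the superdifferential $\del\tau(x)$ satisfies
\begin{equation}\label{upper}
\sigma\le\frac{\diam\Omega}{T-\tau(x)},\qquad x\in\Omega\setminus S .
\end{equation}
Concavity also serves as the entropy condition: by \eqref{shock}, a convex corner moves into the slower state and satisfies the Lax inequalities.

Equation \eqref{weak} says that the locally bounded $1$-form $e\,\xi\cdot dx$ is closed. We denote it by $dm$. Near each point of $\overline\Omega\setminus S$ it has a Lipschitz primitive $m$, so $\int_\gamma dm$ is defined for continuous paths $\gamma$. By Stokes' theorem, the boundary term in \eqref{weak} means that $dm=e(\sigma_0)\,ds$ along $\del\Omega$.

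\begin{proposition}[Classical solutions]\label{P-class}
Consider a smooth solution of (HMCF) on $[0,t_1]$ with compressive data, where either $\Omega$ is strictly convex or $\sigma_0>0$. Its arrival time, extended by the value $t_1$ inside the last curve, is a weak solution.
\end{proposition}

\begin{proof}
The functions $\theta\pm\omega$ are initially nondecreasing in $m$, and remain so by \eqref{diag}. Hence $|\sigma_s|\le(c/e)\kappa$, and the curves are convex. Let $m_+<m_-$ be the feet of the two characteristics through a point with $t>0$. At that point,
$$
2\omega=\omega(0,m_+)+\omega(0,m_-)+\theta(0,m_-)-\theta(0,m_+)>0,
$$
so the curves are strictly nested. In the frame $(\xi,\nu)$,
$$
-D^2\tau=\begin{pmatrix}\kappa/\sigma&\sigma_s/\sigma^2\\ \sigma_s/\sigma^2&(c/e)^2\kappa/\sigma^3\end{pmatrix}\ge0 .
$$
Thus the extended function is concave. Finally, $e\,dx=\sigma\,dt\,dm$ by \eqref{F}. The first term of \eqref{weak} therefore equals $\iint\del_t(\phi\circ F)\,dt\,dm$, which cancels the second.
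\end{proof}

\section{The comparison principle}\label{S-comp}

\begin{theorem}[Comparison and uniqueness]\label{T-comp}
Let $\tau_1,\tau_2$ be weak solutions on the same domain $\Omega$, with maxima $T_1,T_2$ and initial speeds $\sigma_1\le\sigma_2$. Then
$$
\tau_2\le\tau_1\quad\text{on }\{\tau_1<T_1\}.
$$
In particular, two weak solutions with the same data agree up to the time $\min(T_1,T_2)$, and there is at most one global weak solution.
\end{theorem}

The proof uses the action
$$
\Acal(\gamma):=\int L(|\dot\gamma|)\,dt .
$$
We show that the action bounds the energy crossed by any path that stays outside the moving curve, and that equality holds along characteristics.

Fix a weak solution $\tau$. We say that a path {\sl lies on the front} if $\tau(\gamma(t))=t<T$ for all $t$. Every absolutely continuous path on the front satisfies
\begin{equation}\label{flux}
\Big|\frac d{dt}\,m(\gamma(t))\Big|\le\max_{p\in\del\tau(\gamma(t))}e(\sigma)\sqrt{|\dot\gamma|^2-\sigma^2}\le L(|\dot\gamma|)\qquad\text{for a.e. }t .
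\end{equation}
Indeed, let $\gamma$ and $m\circ\gamma$ be differentiable at an interior time $t$. The supergradient inequality, applied on both sides of $t$, gives $p\cdot\dot\gamma=1$ for every $p\in\del\tau(\gamma(t))$. Hence $|\xi\cdot\dot\gamma|=\sqrt{|\dot\gamma|^2-\sigma^2}$ for the associated state. Since $\nabla m=e\xi$ almost everywhere and $\del\tau$ is upper semicontinuous, \eqref{flux} follows.

\begin{lemma}[Exterior paths]\label{L-ext}
Let $t_1<T$, and let $\gamma:[0,t_1]\to\overline\Omega$ be a Lipschitz path with $\tau(\gamma(t))\le t$ for all $t$ and equality at both endpoints. Then $|\int_\gamma dm|\le\Acal(\gamma)$.
\end{lemma}

\begin{proof}
Consider all $H^1$ paths in $\overline\Omega$ that satisfy the same constraint and have the same endpoints and the same integral of $dm$ as $\gamma$. These conditions are closed under uniform convergence. So, for $\delta>0$, the functional $\Acal+\delta\int|\dot\gamma|^2dt$ has a minimizer $\gamma_\delta$ in this class.

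Suppose that $(a,b)$ is a component of the open set $\{t:\tau(\gamma_\delta(t))<t\}$. Near each point of $(a,b)$, a short piece of $\gamma_\delta$ can be replaced by its chord without leaving the class. The integrand is strictly convex, so $\gamma_\delta$ is affine on $[a,b]$. Then $\tau(\gamma_\delta(t))-t$ is concave on $[a,b]$ and vanishes at both ends. It is thus nonnegative, which is a contradiction.

Hence $\gamma_\delta$ lies on the front, and \eqref{flux} gives
$$
\Big|\int_\gamma dm\Big|\le\Acal(\gamma_\delta)\le\Acal(\gamma)+\delta\int|\dot\gamma|^2dt .
$$
We conclude by letting $\delta\to0$.
\end{proof}

\begin{lemma}[Backward characteristics]\label{L-char}
Let $0<t_1=\tau(x)<T$. There are Lipschitz paths $\gamma_\pm:[0,t_1]\to\overline\Omega$ on the front, ending at $x$, such that
$$
\pm\int_{\gamma_\pm}dm=\Acal(\gamma_\pm).
$$
Moreover, $qL(|\dot\gamma_\pm|/q)<L(|\dot\gamma_\pm|)$ almost everywhere, for every $q>1$.
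\end{lemma}

\begin{proof}
We treat $\gamma_+$; the other case follows by reflection. Let $\Lambda$ be an upper bound for $\sqrt{\sigma^2+(c/e)^2}$ on $\{0<\tau\le t_1\}$, which exists by \eqref{upper}.

\smallskip\noindent{\sl Step 1: A characteristic direction.}
Let $0<\tau(y)\le t_1$ and $\dim\del\tau(y)\le1$. We claim that there is a vector $v$ such that
\begin{equation}\label{dir}
|v|\le\Lambda,\qquad\max_{p\in\del\tau(y)}p\cdot v=1,
\end{equation}
\begin{equation}\label{cal}
m(y)-m(y-hv)=hL(|v|)+o(h)\qquad\text{as }h\downarrow0 .
\end{equation}
If $\del\tau(y)$ is a single point, then $m$ is differentiable at $y$ with gradient $e\xi$. By Lemma~\ref{L-struct}, we can take $v=\sigma\nu+(c/e)\xi$.

Otherwise $\del\tau(y)$ is a segment $[p_l,p_r]$, which does not contain $0$. As $h\downarrow0$, the concave functions $z\mapsto(\tau(y+hz)-\tau(y))/h$ converge to $\min(p_l\cdot z,p_r\cdot z)$, and their gradients converge almost everywhere. So $(m(y+hz)-m(y))/h$ converges locally uniformly. The limit is continuous, with gradient $e_l\xi_l$ on the half-plane $\{p_l\cdot z<p_r\cdot z\}$ and gradient $e_r\xi_r$ on the opposite one.

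Let $w$ span the line between these half-planes. Then $p_l\cdot w=p_r\cdot w$ and $e_l\xi_l\cdot w=e_r\xi_r\cdot w$. If $p_l\cdot w=0$, then $\nu_l=\nu_r$ and $e_l=e_r$, contrary to $p_l\ne p_r$. We may therefore normalize $p_l\cdot w=1$. With $\lambda:=e_l\xi_l\cdot w$, both sides of \eqref{RH} equal $w$. Label the states so that \eqref{shock} holds, and set
$$
v:=\sigma_l\nu_l+\frac{c(\sigma_l)}{e_l}\,\xi_l=w+\frac{c(\sigma_l)-\lambda}{e_l}\,\xi_l .
$$
We have $c(\sigma_l)>\lambda$, either because $\lambda<0$ or by the Lax inequalities. Also $\nu_r\cdot\xi_l=-\sin\alpha<0$. Hence $p_r\cdot v<1=p_l\cdot v$. This proves \eqref{dir} and shows that $-v$ lies in the half-plane of the state $l$. Since $e_l\xi_l\cdot v=c(\sigma_l)=L(|v|)$, we obtain \eqref{cal}.

\smallskip\noindent{\sl Step 2: Dynamic programming.}
Let $0<t=\tau(y)\le t_1$, and let $v$ satisfy \eqref{dir}. Such a vector exists at every such $y$: take $p/|p|^2$, where $p\in\del\tau(y)$ has maximal length. The concave function $r\mapsto\tau(y-rv)$ has initial slope $-1$. So for $0\le h\le t$ the equation $\tau(y-r(h)v)=t-h$ defines a $1$-Lipschitz function $r(h)=h+o(h)$. This gives a path on the front from $\del\Omega$ to $y$, of speed at most $|v|$.

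Let $f(t)$ be the minimum of $\Acal(\gamma)-\int_\gamma dm$ over all $\Lambda$-Lipschitz paths on the front that are defined on $[t,t_1]$ and end at $x$. The minimum is attained, by compactness and the convexity of $L$. Using \eqref{flux}, and extending a minimizer backward as above, we find
$$
f(t)\le f(t-h)\le f(t)+Ch .
$$
Superdifferentials at distinct points have disjoint interiors, so only countably many of them are two-dimensional. For all but countably many $t$, we can thus extend the minimizer in the direction found in Step 1. This gives $f(t-h)\le f(t)+o(h)$. Therefore the Lipschitz function $f$ is constant, and $f(0)=f(t_1)=0$.

Let $\gamma_+$ be a minimizer for $t=0$. Along it, equality holds in \eqref{flux} almost everywhere. Hence the maximum defining $L(|\dot\gamma_+|)$ is attained at some $\sigma>0$, and Lemma~\ref{L-struct} gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-comp}]
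Suppose that $\tau_1(x_0)<\min(T_1,\tau_2(x_0))$. Choose $q>1$ and $\eps>0$ so that $\widetilde\tau:=q\tau_1+\eps$ still satisfies $\widetilde\tau(x_0)<\tau_2(x_0)$. Let $x$ minimize $\widetilde\tau$ on the compact set $\{\widetilde\tau\le\tau_2\}$, which does not meet $\del\Omega$. Set $t_1:=\tau_1(x)$ and $t_2:=\widetilde\tau(x)$. Then $0<t_1<T_1$ and $t_2<T_2$. By concavity, the annulus $A:=\{\tau_1\le t_1\}$ is the closure of $\{\tau_1<t_1\}$. Hence
$$
\tau_2\le\widetilde\tau\le t_2\quad\text{on }A,\qquad \tau_2(x)=t_2 .
$$
In particular, the forms $dm_1$ and $dm_2$ of both solutions are defined on $A$.

Let $\gamma_\pm$ be the characteristics of $\tau_1$ ending at $x$. We delay them and slow them down by setting
$$
\widetilde\gamma_\pm(t):=\gamma_\pm\big(\max(t-\eps,0)/q\big),\qquad 0\le t\le t_2 .
$$
These paths satisfy the hypotheses of Lemma~\ref{L-ext} for $\tau_2$. Since $L(0)=0$, the two lemmas give
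$$
\pm\int_{\gamma_\pm}dm_2\le\Acal(\widetilde\gamma_\pm)=\int_0^{t_1}qL(|\dot\gamma_\pm|/q)\,dt<\Acal(\gamma_\pm)=\pm\int_{\gamma_\pm}dm_1 .
$$
Let $\Gamma$ be $\gamma_+$ followed by the reverse of $\gamma_-$. Adding the two inequalities, we get
\begin{equation}\label{contra}
\int_\Gamma dm_2<\int_\Gamma dm_1,\qquad \int_\Gamma dm_1>0 .
\end{equation}
The endpoints of $\Gamma$ lie on $\del\Omega$, and $A$ retracts onto $\del\Omega$ along the rays from a maximum point of $\tau_1$. Both forms are closed. So $\Gamma$ may be replaced in \eqref{contra} by a monotone path in $\del\Omega$, possibly winding several times. The second inequality shows that this path is positively oriented. The first then contradicts $e(\sigma_2)\ge e(\sigma_1)$.

The statements on uniqueness follow by exchanging the two solutions, and by noting that $\{\tau<T\}$ is dense for a global solution.
\end{proof}

\section{Evolution of polygons}\label{S-poly}

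By {\sl polygonal data} we mean compressive data on a convex polygon, with a positive constant speed on each side. A vertex satisfying \eqref{shock}, where $l$ is the side with smaller $m$, is called a {\sl $\pm$ shock} according to the sign of $\lambda$. Its {\sl strength} is $d=|\omega_l-\omega_r|$. By Lemma~\ref{L-struct}, its angle satisfies
\begin{equation}\label{ad}
\alpha_\infty(d)\le\alpha<d .
\end{equation}

Consider a vertex with exterior angle $\Theta\in[\alpha(\sigma_l,\sigma_r),\pi)$. There is a unique $\sigma_*\ge\max(\sigma_l,\sigma_r)$ such that
\begin{equation}\label{riemann}
\alpha(\sigma_l,\sigma_*)+\alpha(\sigma_r,\sigma_*)=\Theta .
\end{equation}
We resolve the vertex by inserting a new side with speed $\sigma_*$ and normal angle $\theta_l+\alpha(\sigma_l,\sigma_*)$. This side is bounded by a $-$ shock on the left and a $+$ shock on the right. Both shocks are present unless $\Theta=\alpha(\sigma_l,\sigma_r)$. The next lemma shows that the same procedure applies whenever shocks meet, so that rarefaction waves never appear.

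\begin{lemma}[Interactions]\label{L-inter}
Suppose that two or more shocks meet and that their angles add up to $\Theta<\pi$. Then the resulting vertex is resolved into exactly two shocks. For each sign, the strength of the outgoing shock is at least the total strength of the incoming shocks of that sign.
\end{lemma}

\begin{proof}
The strict triangle inequality gives $\Theta>\alpha(\sigma_l,\sigma_r)$, which proves the first claim. Let $J_\pm$ be the incoming total strengths. From left to right, $\omega$ increases across $-$ shocks and decreases across $+$ shocks. So we can define $\overline\sigma$ by
$$
\omega(\overline\sigma)=\omega_l+J_-=\omega_r+J_+ .
$$
Stack the jumps of the $-$ shocks on top of each other, in their order, starting from $\omega_l$. Each jump now begins at least as high as it did originally, so its angle has not increased, by part 3 of Lemma~\ref{L-struct}. By the triangle inequality, $\alpha(\sigma_l,\overline\sigma)$ is at most the total angle of the $-$ shocks. The same argument, starting from the right, bounds $\alpha(\sigma_r,\overline\sigma)$ by the total angle of the $+$ shocks. Comparison with \eqref{riemann} gives $\sigma_*\ge\overline\sigma$.
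\end{proof}

\begin{lemma}[Upper bound for the speed]\label{L-speed}
Consider polygonal data with energy at most $E$ and diameter at most $R$. If the polygon contains a disc of radius $r$, then all speeds are bounded by a constant $C(E,R,r)$.
\end{lemma}

\begin{proof}
Choose $a$ with $e(a)\ge2E/r$. The sides faster than $a$ have total length at most $r/2$. Suppose that the largest speed $b$ exceeds $a$, and take a maximal closed arc of such sides that contains a fastest one. The sides adjacent to this arc have speeds at most $a$. So the normal turns by at least $2\alpha(a,b)$ from the one to the other.

Let $o$ be the center of the disc and $x$ a point of the arc. Every inward normal $\nu$ at a point $y$ of the arc satisfies $(o-y)\cdot\nu\ge r$, hence $(o-x)\cdot\nu\ge r/2$. So the normal turns by at most $2\arccos(r/2R)$. Thus $\alpha(a,b)\le\arccos(r/2R)<\pi/2$, which bounds $b$.
\end{proof}

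\begin{proposition}[Polygonal solutions]\label{P-poly}
Polygonal data admit a global weak solution, which has finitely many interactions on $[0,t]$ for each $t<T$. The speed $\sigma(t,m)$ is nondecreasing in $t$.
\end{proposition}

\begin{proof}
Resolve all vertices at $t=0$, move the shocks with their speeds $\lambda$, and resolve again whenever shocks meet. This defines piecewise constant functions $\sigma,\theta$ of $(t,m)$. The angle $\theta$ is nondecreasing in $m$ and gains $2\pi$ over a period. The speed is nondecreasing in $t$, since every shock moves into the slower state. By Lemma~\ref{L-jump}, the equations \eqref{F} integrate to a continuous map $F$. It describes a convex polygon $K_t$ whose sides move inward, and which is compressive by the triangle inequality. As long as $K_t$ has interior, its exterior angles are less than $\pi$ and Lemma~\ref{L-inter} applies.

Let $T$ be the supremum of the times reached with finitely many interactions and nonempty interior. It is finite, because $\sigma\ge\min\sigma_0>0$. Suppose that $S:=\bigcap_{t<T}K_t$ has interior. Then interactions accumulate at $T$, and the speeds are bounded by Lemma~\ref{L-speed}.

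The number of shocks never increases for $t>0$, so it is constant near $T$. Label their positions in increasing order $m_i(t)$, $i\in\mathbb Z$. Each $m_i$ has a limit at $T$. Take a maximal string $m_i,\dots,m_k$, with $i<k$, in which any two consecutive shocks meet infinitely often. Its members have a common limit, so the string is finite by periodicity. Near $T$, the shock $m_i$ meets only its right neighbor, and after the first such meeting it is always a $-$ shock. Likewise $m_k$ is eventually a $+$ shock. Then $m_k-m_i$ is eventually strictly increasing and cannot tend to $0$. This contradiction shows that $S$ has empty interior.

Define $\tau$ to be the arrival time, with $\tau=T$ on $S$. For $t<T$, the function $\min(\tau,t)$ is piecewise affine and concave across each edge, hence concave. So $\tau$ is continuous and concave, and \eqref{weak} follows as in Proposition~\ref{P-class}.
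\end{proof}

We call $t\in(0,T)$ a {\sl regular time} of a polygonal solution if no interaction takes place at $t$.

\begin{lemma}[Characteristics of polygons]\label{L-back}
Let $(t,m)$, with $t>0$, lie on no shock. The backward $\pm$ characteristic from this point reaches the initial time. At positive times it meets no $\pm$ shock and no interaction point. Moreover, $2\omega(t,m)$ is at least the total curvature of the open arc $(m-c_0t,m+c_0t)$ of the initial polygon.
\end{lemma}

\begin{proof}
By the Lax inequalities, the $+$ characteristics on both sides of a $+$ shock run into it as time increases. So a backward one cannot reach such a shock. Nor can it reach an interaction point, since none of the three outgoing sectors contains its own direction $\dot m=c$. It crosses the $-$ shocks transversally. At each crossing, in the forward direction, $\omega-\theta$ increases by $d-\alpha>0$. Symmetrically, $\omega+\theta$ is nondecreasing along the $-$ characteristic. The feet satisfy $m_+\le m-c_0t$ and $m_-\ge m+c_0t$. Adding the two inequalities and using $\omega\ge0$ at the feet gives the last claim.
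\end{proof}

\section{Global existence}\label{S-global}

From now on, arrival times are extended by zero outside their domains. We say that data $(\Omega_j,\sigma_j)$ {\sl converge} to $(\Omega,\sigma_0)$ if $\overline\Omega_j\to\overline\Omega$ in the Hausdorff distance and the boundary measures $e(\sigma_j)\,ds$ converge weakly to $e(\sigma_0)\,ds$. When $\Omega$ is not strictly convex, we also require the $\sigma_j$ to have a common positive lower bound.

\begin{theorem}[Global well-posedness]\label{T-global}
Consider the class of compressive data $(\Omega,\sigma_0)$ for which $\Omega$ is strictly convex or $\inf\sigma_0>0$.
\begin{enumerate}[1.]
\item For all data in this class there is exactly one global weak solution.
\item For smooth data, it coincides with the classical solution as long as the latter exists.
\item If data converge within this class, then their arrival times converge uniformly.
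\end{enumerate}
\end{theorem}

\begin{proof}
{\sl Step 1: Compactness.} Let polygonal data $(\Omega_j,\sigma_j)$ converge to $(\Omega,\sigma_0)$, and let $\tau_j$ be their solutions. We claim that for each $\eps>0$, the speeds at times $t\ge\eps$ have a positive lower bound that is uniform for large $j$.

This is clear if the $\sigma_j$ have a common positive lower bound. Otherwise $\Omega$ is strictly convex. The $\sigma_j$ are uniformly bounded by Lemma~\ref{L-speed}, so arcs of $\del\Omega_j$ with energy $2c_0\eps$ have length bounded below. For large $j$ their total curvature is also bounded below, since otherwise a sequence of such arcs would converge to a segment in $\del\Omega$. The claim now follows from Lemma~\ref{L-back}.

For each $\eps$, the functions $\max(\tau_j,\eps)$ are thus uniformly Lipschitz for large $j$. A subsequence of $\tau_j$ converges uniformly to a continuous function $\tau$, which is concave on $\overline\Omega$ and vanishes outside $\Omega$. The gradients converge almost everywhere, by concavity. Let $S$ be the maximum set of $\tau$ in $\overline\Omega$.

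Suppose that $S$ contains a disc $B_{3r}$. Let $y_j$ minimize $\tau_j$ on the concentric disc $\overline B_r$. Up to the time $\tau_j(y_j)$ the polygon contains $B_r$. By Lemma~\ref{L-speed}, $\del\tau_j(y_j)$ therefore contains a vector whose length is bounded below. But $\tau_j$ converges uniformly to a constant on $B_{2r}$, which forces all its supergradients on $\overline B_r$ to tend to zero. Hence $S$ has empty interior, and in particular $\max\tau>0$.

On compact sets disjoint from $S$, the speeds are uniformly bounded for large $j$, by \eqref{upper}. So \eqref{weak} passes to the limit, and $\tau$ is a global weak solution. By Theorem~\ref{T-comp}, the whole sequence converges to it.

\smallskip\noindent{\sl Step 2: Circumscribed polygons.}
Let $x_1,x_2,\dots$ be a dense sequence of regular points of $\del\Omega$. For large $j$, let $\Omega_j$ be the polygon cut out by the tangent lines at $x_1,\dots,x_j$. Give the side through $x_i$ the speed $\max(\sigma_0(x_i),1/j)$. These data are well defined and compressive, by part 2 of Lemma~\ref{L-struct}.

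Parametrize all boundaries radially from a point of $\Omega$. On the ray through a regular point of $\del\Omega$, the positions and the normals converge. So do the length elements and, by compressivity, the speeds. Dominated convergence gives
\begin{equation}\label{dataconv}
\int_{\del\Omega_j}g(x,\nu,\sigma_j)\,ds\to\int_{\del\Omega}g(x,\nu,\sigma_0)\,ds
\end{equation}
for every continuous $g$. Step 1 now proves existence. Uniqueness and the second assertion follow from Theorem~\ref{T-comp} and Proposition~\ref{P-class}.

For the third assertion, replace the $j$-th data of a convergent sequence by circumscribed polygonal data. If these are close enough, they still converge, and the $j$-th arrival time changes by less than $1/j$. Then Step 1 applies.
\end{proof}

We record a consequence of concavity. If $\tau_j\to\tau$ as above and $t_j\to t\in[0,T)$, then the superlevel sets $K^j_{t_j}$ of $\tau_j$ in $\overline\Omega_j$ converge to $K_t$ in the Hausdorff distance. Moreover $K_t\to S$ as $t\to T$.

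\section{Finite-time extinction at a point}\label{S-point}

\begin{theorem}[Convergence to a point]\label{T-point}
For strictly compressive data, $K_t$ is strictly convex for all $t<T$, and $K_t$ shrinks to a single point as $t\to T$.
\end{theorem}

\begin{proof}
We use the circumscribed polygons of the previous proof. The point is that $+$ shocks are initially present on every arc and can never lose strength.

\smallskip\noindent{\sl Step 1: Initial strength.}
We show that for each $\delta>0$ there is $\rho(\delta)>0$ such that, for large $j$, the $+$ shocks issuing from any open arc of $\del\Omega_j$ with energy $\delta$ have total strength at least $\rho(\delta)$.

Such arcs have length bounded below. So there is a fixed finite subset of $\{x_i\}$ such that, for large $j$, each arc contains two of its points $x\ne y$. Let $J_\pm$ be the total strengths of the shocks issuing between them. Then $J_++J_-\ge\angle(x,y)$ by \eqref{ad}, while $|J_+-J_-|\le|\omega(\sigma_0(x))-\omega(\sigma_0(y))|$. By \eqref{strict}, this gives a positive lower bound for $J_+$.

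\smallskip\noindent{\sl Step 2: Uniform convexity.}
Fix $\ell,t_0>0$. We show that, for large $j$ and every regular time $t\ge t_0$, each arc of $\del K^j_t$ with length at least $\ell$ has total curvature at least $\Theta_0(\ell,t_0)>0$.

Let $[m_1,m_2]$ be such an arc, with endpoints that are not vertices. We may assume that its total curvature is at most $1$. On one of its sides we have $e\le E_j/\ell$, where the total energies $E_j$ are bounded. All speeds on the arc are within $\alpha$-distance $1<\pi/2$ of the speed of that side. Hence they are bounded by some $b=b(\ell)$. Also $m_2-m_1\ge e_0\ell$.

Write the backward $+$ characteristics from $(t,m_1)$ and $(t,m_2)$ as graphs $g_1,g_2$ over the $m$-axis, with feet $f_1,f_2$. Thus
$$
g_i'(m)=1/c\big(\sigma(g_i(m),m)\big)\le1/c_0 .
$$
If $f_2\ge m_1$, then $f_2-f_1\ge c_0t_0$. Otherwise we use that $\sigma$ is nondecreasing in time. First, $\sigma\le b$ below the arc, so $g_1(m_1)-g_2(m_1)\ge e_0\ell/c(b)$. Second, $g_1'\le g_2'$ wherever $g_1>g_2$, so the gap does not shrink as $m$ decreases. Hence $g_1(f_2)\ge e_0\ell/c(b)$. In both cases,
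$$
f_2-f_1\ge\delta:=c_0\min\big(t_0,\ e_0\ell/c(b)\big).
$$

By Lemmas~\ref{L-back} and~\ref{L-inter}, the total strength of the $+$ shocks between the two characteristics is nondecreasing in time. At time $t$ it is therefore at least $\rho(\delta)$. Each shock on the arc has angle at most $1$, so its strength is at most $d_1:=\alpha_\infty^{-1}(1)$. By \eqref{ad} and concavity, it satisfies $\alpha\ge d/d_1$. The total curvature of the arc is thus at least $\rho(\delta)/d_1$.

\smallskip\noindent{\sl Step 3: Conclusion.}
The set $K_0$ is strictly convex by \eqref{strict}. Suppose that $S$, or $\del K_t$ for some $0<t<T$, contains a segment. There are regular times $t_j$, bounded away from $0$, such that $K^j_{t_j}$ converges to $S$ or to $K_t$, respectively. Over the middle half of the segment, $\del K^j_{t_j}$ contains the graph of a convex function whose slopes tend to zero uniformly. This contradicts Step 2.
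\end{proof}

\subsection*{An example of collapse to a segment}

Strictness cannot be dropped from Theorem~\ref{T-point}. Start the rectangle $[-R,R]\times[-1,1]$ with speed $1$. At each end a symmetric cap forms, bounded by two shocks that run into the long sides. Their angles start at $\pi/4$ and do not decrease, by Lemma~\ref{L-inter}. So each half of the cap turns by at most $\pi/4$, and all speeds in the cap are comparable to the largest one, $\sigma$.

If a length $\ell(t)$ of each long side has been absorbed, the cap has energy $2+2\ell$ and length at least $2(1-t)$. Hence
$$
\dot\ell\le c(1,\sigma)\le\sqrt2\,\sigma\le C\sqrt{(1+\ell)/(1-t)} .
$$
Thus $\ell$ is bounded independently of $R$. For large $R$ the long sides survive until they meet at $t=1$, and $S$ is a segment.

\section{The shape near extinction}\label{S-shape}

\subsection*{Persistence of corners}

For a polygonal solution, consider the sum over all shocks
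$$
\Dcal(t):=\sum(d-\alpha)=\sum d-2\pi>0 .
$$
By Lemma~\ref{L-inter}, this quantity is nondecreasing. It measures how much of the curvature is concentrated in large corners. In the parabolic flow the monotone quantities drive the curve toward the circle, whereas this one drives it away.

\begin{theorem}[Only circles shrink to round points]\label{T-corner}
Consider strictly compressive data other than a circle with constant speed. There are $t_0<T$ and $\alpha_0>0$ such that $K_t$ has a corner with exterior angle at least $\alpha_0$ for every $t\in(t_0,T)$. In particular, no sequence of rescaled and translated sets $K_{t_i}$, with $t_i\to T$, converges to a disc.
\end{theorem}

\begin{proof}
Let $\Dcal_j$ be the quantity above for the $j$-th circumscribed polygon.

\smallskip\noindent{\sl Step 1: The alternative.}
Suppose that $\Dcal_j(t_0)\ge2\pi\eps>0$ for some $t_0<T$, along a subsequence. At every later regular time, some shock then satisfies
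$$
d\ge(1+\eps)\alpha\ge(1+\eps)\alpha_\infty(d).
$$
Since $\alpha_\infty'(0)=1$, this bounds $d$, and hence $\alpha$, from below. Corners with angle at least $\alpha_0$ persist under Hausdorff limits of convex sets, so both conclusions follow.

We may therefore assume that $\Dcal_j(t)\to0$ for every $t<T$. We must show that the data are a circle with constant speed.

\smallskip\noindent{\sl Step 2: Conservation laws.}
Regard $c$ as a smooth positive function of $\omega\in\R$. Let $k\ne0$ be an integer and let $h(\omega)$ solve
\begin{equation}\label{ode}
(ch')'+k^2c\,h=0 .
\end{equation}
Since $c'/c$ tends to a positive constant as $\omega\to\infty$, this is a damped oscillator, and $h(\omega)\to0$. The functions $\eta:=h\nu^k$ and $\psi:=ch'\nu^k/(ik)$ satisfy $\psi_\theta=c\eta_\omega$ and $\psi_\omega=c\eta_\theta$. Let $[\cdot]$ denote the jump from left to right. For a polygonal solution,
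$$
\frac d{dt}\int\eta\,dm=-\sum\big(\lambda[\eta]+[\psi]\big),
$$
since the jumps of $\psi$ add up to zero. At a $\pm$ shock we have $[\omega]=\mp d$, $[\theta]=d+o(d)$ and $\lambda=\pm c+o(1)$ as $d\to0$. Hence each term in the sum is $o(d)$, uniformly for bounded speeds.

Fix $t<T$. On $[0,t]$ the speeds are uniformly bounded for large $j$, by \eqref{upper}. As $d-\alpha>0$ for distinct speeds, the condition $\Dcal_j(t)\to0$ forces the largest strength on $[0,t]$ to tend to zero. The total strength tends to $2\pi$. Hence the change of $\int\eta\,dm$ between the times $0$ and $t$ tends to zero.

Split the integral at time $t$ according to whether the speed exceeds a number $b$. With \eqref{dataconv}, we obtain
$$
\Big|\int_{\del\Omega}h\,\nu^k\,dm\Big|\le E\sup_{\omega\ge\omega(b)}|h|+C_h\,e(b)\operatorname{length}(\del K_t),
$$
where $C_h$ bounds $|h|$ on the range of $\omega$. By Theorem~\ref{T-point}, the length tends to zero as $t\to T$. Letting $t\to T$ and then $b\to\infty$, we find
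\begin{equation}\label{moments}
\int_{\del\Omega}h(\omega)\,\nu^k\,dm=0
\end{equation}
for all $k\ne0$ and all solutions $h$ of \eqref{ode}.

\smallskip\noindent{\sl Step 3: Rigidity.}
Let $(\theta_*,\omega_*)$ be the initial state at a regular point $x_*$. Let $\phi_\eps\ge0$ be a smooth function on the circle with mean value $1$, supported within distance $\eps$ of $\theta_*$. Solve the linear wave equation
$$
(c\,\eta_\omega)_\omega=c\,\eta_{\theta\theta},\qquad \eta=0,\quad c\,\eta_\omega=\phi_\eps\quad\text{at }\omega=\omega_* .
$$
The nonzero Fourier modes of $\eta$ solve \eqref{ode}, and its mean value in $\theta$ is $\int_{\omega_*}^\omega dw/c(w)$. So \eqref{moments} gives
\begin{equation}\label{mean}
\int_{\del\Omega}\eta(\theta,\omega)\,dm=\int_{\del\Omega}\Big(\int_{\omega_*}^{\omega}\frac{dw}{c(w)}\Big)dm .
\end{equation}
By Riemann's representation formula, $\eta$ is bounded independently of $\eps$ for bounded $\omega$. It vanishes where the distance on the circle from $\theta$ to $\theta_*$ exceeds $|\omega-\omega_*|+\eps$. By \eqref{strict}, the integrand on the left of \eqref{mean} therefore tends to zero as $\eps\to0$, at every regular point other than $x_*$.

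Thus the right side of \eqref{mean} vanishes. It is a strictly decreasing function of $\omega_*$, so $\omega_*$ does not depend on $x_*$. That is, $\sigma_0$ is constant. Now \eqref{moments} says that $\int_{\del\Omega}\nu^k\,ds=0$ for all $k\ne0$. The length of $\del\Omega$ is thus uniformly distributed over the normal directions, and $\Omega$ is a disc by Minkowski's uniqueness theorem.
\end{proof}

\subsection*{Stability of regular polygons}

Start a regular $k$-gon $P$, centered at the origin, with constant speed $a_0>0$. By \eqref{riemann}, each vertex is cut off by a new side whose speed $a_1$ satisfies $\alpha(a_0,a_1)=\pi/k$. The old sides disappear simultaneously, leaving a smaller regular $k$-gon, and the process repeats. For shock fronts, this is the solution of Schwendeman and Whitham \cite{SW}.

The successive speeds $a_i$ tend to infinity. By part 3 of Lemma~\ref{L-struct},
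\begin{equation}\label{dstar}
\omega(a_{i+1})-\omega(a_i)\to d_*:=\alpha_\infty^{-1}(\pi/k).
\end{equation}
Call a set {\sl symmetric} if it is invariant under the rotation by $2\pi/k$ about the origin. At all times the curve belongs to the family $\Pcal_k$ of symmetric equiangular polygons with $k$ or $2k$ sides.

\begin{theorem}[Stability up to extinction]\label{T-stable}
Given $P$, $a_0>0$ and $\eps>0$, there is $\delta>0$ with the following property. Let a symmetric convex set within Hausdorff distance $\delta$ of $P$ start with constant speed $a_0$. Then, for every $t<T$, the set $K_t$ is within Hausdorff distance $\eps\diam K_t$ of a member of $\Pcal_k$.
\end{theorem}

\begin{proof}
Suppose that the conclusion fails for domains $\Omega_j\to P$ at times $t_j$. By Theorem~\ref{T-global}, and after halving $\eps$, we may assume that each $\Omega_j$ is a symmetric polygon and that $t_j$ is a regular time. The solutions converge to the one issued from $P$. So $t_j$ must tend to the extinction time of $P$.

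Consider one period of the symmetry. Since $\omega$ is periodic, the $+$ shocks and the $-$ shocks in it have the same total strength $J_j(t)$. This function is nondecreasing in $t$, and it bounds the oscillation of $\omega$. At a fixed regular time of the solution issued from $P$, two speeds $a_i,a_{i+1}$ are present. By the convergence of gradients, the nearby solutions have sides with speeds tending to these values. Hence \eqref{dstar} gives $\liminf J_j\ge d_*$, where $J_j:=J_j(t_j)$.

Let $\Theta_j^\pm$ be the total angle, and $d_j^\pm$ the largest strength, of the $\pm$ shocks in one period at time $t_j$. Since $\alpha_\infty(d)/d$ is strictly decreasing,
$$
\Theta_j^\pm\ge J_j\,\frac{\alpha_\infty(d_j^\pm)}{d_j^\pm}\ge\alpha_\infty(J_j),
\qquad \Theta_j^++\Theta_j^-=\frac{2\pi}k=2\alpha_\infty(d_*).
$$
It follows that $J_j\to d_*$, and then that $d_j^\pm\to d_*$. So $K^j_{t_j}$ has $2k$ corners whose angles tend to $\pi/k$.

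Rescale these sets to diameter $1$. By symmetry they contain a fixed disc. The normal cones of the $2k$ corners fill the circle in the limit. Hence every limit is a symmetric polygon whose side normals lie among $2k$ equally spaced directions. It belongs to $\Pcal_k$, which is a contradiction.
\end{proof}

\section{Converging fronts in geometrical shock dynamics}\label{S-GSD}

In Whitham's theory \cite{W}, a strong shock front with Mach number $\sigma$ obeys \eqref{F}, where $1/e$ is the width of a ray tube and $e(\sigma)=\sigma^\beta$. The exponent $\beta>0$ depends on the gas. The corners \eqref{RH} are Whitham's shock-shocks. We now set
$$
c=\sigma^{\beta+1}/\sqrt\beta,\qquad\omega=\sqrt\beta\,\log\sigma,
$$
and keep all other definitions.

\begin{theorem}
Theorems~\ref{T-comp}, \ref{T-global}, \ref{T-point}, \ref{T-corner} and~\ref{T-stable} hold for $e=\sigma^\beta$, for every $\beta>0$, provided that the initial speeds have a common positive lower bound.
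\end{theorem}

\begin{proof}
Equations \eqref{diag} and Lemma~\ref{L-jump} are unchanged, and so is the proof of part 1 of Lemma~\ref{L-struct}. By \eqref{calpha}, the angle of a shock depends only on its strength:
$$
\alpha=\alpha_\infty(d)=2\arctan\sqrt{\tanh\frac{d}{2\sqrt\beta}\,\tanh\frac{\sqrt\beta\,d}{2}} .
$$
As before, this function is increasing and strictly concave, with slope $1$ at the origin and limit $\pi/2$. Parts 2 and 3 follow. For part 4, the maximum is attained at $\sigma^2=\beta V^2/(\beta+1)$, and $L$ is a positive multiple of $V^{\beta+1}$.

The proofs used three further facts. The first is that $c'/c$ has a positive limit as a function of $\omega$; here it is the constant $(\beta+1)/\sqrt\beta$. The second is the existence of lower bounds $c_0,e_0$, for which we take the values of $c,e$ at the lower bound of the initial speeds. The third is the last assertion of Lemma~\ref{L-back}, together with its smooth version in Proposition~\ref{P-class}. It served only to bound the speed from below, and that now follows from the monotonicity of $\sigma$ in time.
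\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} S. Baskar and P. Prasad, \emph{Riemann problem for kinematical conservation laws and geometrical features of nonlinear wavefronts}, IMA J. Appl. Math. \textbf{69} (2004), 391--419.

\bibitem{BF} H. Busemann and W. Feller, \emph{Kr\"ummungseigenschaften konvexer Fl\"achen}, Acta Math. \textbf{66} (1936), 1--47.

\bibitem{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.

\bibitem{D} C.M. Dafermos, \emph{Polygonal approximations of solutions of the initial value problem for a conservation law}, J. Math. Anal. Appl. \textbf{38} (1972), 33--41.

\bibitem{DN} K. Deckelnick and R. N\"urnberg, \emph{Discrete hyperbolic curvature flow in the plane}, SIAM J. Numer. Anal. \textbf{61} (2023), 1835--1857.

\bibitem{GH} M. Gage and R.S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. \textbf{23} (1986), 69--96.

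\bibitem{KLW} D.-X. Kong, K. Liu, and Z.-G. Wang, \emph{Hyperbolic mean curvature flow: evolution of plane curves}, Acta Math. Sci. Ser. B \textbf{29} (2009), 493--514; preprint arXiv:0803.0408.

\bibitem{LS} P.G. LeFloch and K. Smoczyk, \emph{The hyperbolic mean curvature flow}, J. Math. Pures Appl. \textbf{90} (2008), 591--614; arXiv:0712.0091.

\bibitem{MPSW} W. Mostert, D.I. Pullin, R. Samtaney, and V. Wheatley, \emph{Spontaneous singularity formation in converging cylindrical shock waves}, Phys. Rev. Fluids \textbf{3} (2018), 071401.

\bibitem{N} T. Nishida, \emph{Global solution for an initial boundary value problem of a quasilinear hyperbolic system}, Proc. Japan Acad. \textbf{44} (1968), 642--646.

\bibitem{O} O.A. Oleinik, \emph{On the uniqueness of the generalized solution of the Cauchy problem for a nonlinear system of equations occurring in mechanics}, Uspekhi Mat. Nauk \textbf{12} (1957), no.~6, 169--176.

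\bibitem{R} R.T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{SW} D.W. Schwendeman and G.B. Whitham, \emph{On converging shock waves}, Proc. Roy. Soc. London Ser. A \textbf{413} (1987), 297--311.

\bibitem{SJ} J.A. Smoller and J.L. Johnson, \emph{Global solutions for an extended class of hyperbolic systems of conservation laws}, Arch. Rational Mech. Anal. \textbf{32} (1969), 169--189.

\bibitem{W} G.B. Whitham, \emph{A new approach to problems of shock dynamics. Part I: Two-dimensional problems}, J. Fluid Mech. \textbf{2} (1957), 145--171.

\end{thebibliography}

\end{document}
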